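\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage{fullpage}

\title{The singularity conjecture holds for lattices of real rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sN}{\mathsf{N}}
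\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
Consider a lattice in a simple Lie group of real rank one, and a finitely supported admissible random walk on it. We show that the hitting measure of the walk is singular with respect to Lebesgue measure, and that the inequality between entropy, speed and volume growth is strict. The main case is that of cocompact lattices in $\mathrm{Sp}(n,1)$ and $F_4^{-20}$, which have property (T). The key argument uses a von Neumann index to show that an absolutely continuous hitting measure, together with a discrete series representation, would produce an $\ell^2$-kernel for a twisted Markov operator. Such a kernel vanishes for algebraic reasons.
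\end{abstract}

\section{Introduction and statements of results}

Let $X$ be a rank one symmetric space of noncompact type with a basepoint $o$, and let $\sG$ be the identity component of its isometry group. Thus $X$ is a real hyperbolic space, a complex or quaternionic hyperbolic space of dimension $n\ge2$, or the octonionic hyperbolic plane. We scale the metric so that the largest sectional curvature is $-1$, and write $Q$ for the exponential growth rate of the volume of balls. Let $\Gamma<\sG$ be a lattice, and let $\mu$ be a finitely supported probability measure on $\Gamma$ which is \emph{admissible}, meaning that its support generates $\Gamma$ as a semigroup. The random walk $Z_n=g_1\dotsm g_n$ with steps of law $\mu$ has an asymptotic entropy $h$ and a speed
\[
\ell=\lim_{n\to\infty}\frac1n\dist(o,Z_no).
\]
Almost surely $Z_no$ converges to a point of the sphere $\partial X$. The law $\nu$ of this point is the \emph{hitting measure}.

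If infinite support is allowed, $\nu$ can be the Lebesgue measure~\cite{Fur71,LS84}. The \emph{singularity conjecture}~\cite{DKN09,KLP11} predicts that this never happens for finite support, even up to a density. Our main result confirms it in rank one.

\begin{maintheorem}[Hitting measures are singular]\label{thm:singular}
Let $\Gamma<\sG$ be a lattice and let $\mu$ be a finitely supported admissible probability measure on $\Gamma$. Then $\nu$ is singular with respect to the Lebesgue measure on $\partial X$.
\end{maintheorem}

One always has $h\le Q\ell$, and Theorem~\ref{thm:singular} has the following counterpart for the speed.

\begin{maintheorem}\label{thm:speed}
Under the same assumptions, $h<Q\ell$.
\end{maintheorem}

For lattices with cusps these statements go back to Guivarc'h and Le Jan~\cite{GLJ90}, and they are proved in this generality by Gekhtman and Tiozzo~\cite{GT20}. The cocompact case is much more recent. Kosenko and Tiozzo~\cite{KT22} treated walks on the side pairings of symmetric polygons. Azemar, Gadre, Gou\"ezel, Haettel, Lessa and Uyanik~\cite{AGG23} showed that the speed of a walk on a surface group is proper on Teichm\"uller space, which gives singularity outside a compact set of hyperbolic structures. In 2026 the conjecture was proved for all cocompact Fuchsian groups by B\'enard~\cite{Ben26} and, independently, by Kosenko and Tiozzo~\cite{KT26}. Bogachev~\cite{Bog26} then proved it for a class of hyperbolic lattices which, thanks to the surface subgroups of Kahn and Markovic, contains all cocompact Kleinian groups.

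The heart of this paper is the case of cocompact quaternionic and octonionic lattices. These groups have property (T), so they have no codimension one subgroups~\cite{NR98}, and there is no invariant measured family of walls along which to cut the walk~\cite{RS98}. Our proof for them uses no walls. It covers complex hyperbolic lattices at no extra cost. To complete the statement we treat real hyperbolic lattices by a separate short argument, which does cut along hyperplanes.

The strategy is as follows. Given a finite dimensional representation $(\tau,V)$ of $\sG$, we look for a nonzero function $F:\Gamma\to V$ with
\begin{equation}\label{eq:twisted}
F(z)=\sum_{g\in\Gamma}\mu(g)F(zg)\qquad\text{and}\qquad\sum_{z\in\Gamma}|\tau(z)^{-1}F(z)|^2<\infty.
\end{equation}
Since $\mu$ has finite support, a theorem of Boschheidgen and Jaikin-Zapirain~\cite{BJZ22} on twisted $\ell^2$-Betti numbers says that there is none. For Brownian motion on $X$ and a suitable $V$, such functions do exist, and they come from discrete series representations of $\sG$. We show that if $\nu$ were absolutely continuous, the random walk would inherit a solution.

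There is a difficulty here. One can integrate the boundary values of a Brownian solution against the measures $z\nu$, but the density of $\nu$ need not be differentiable, so the result need not be square summable. Our route is therefore indirect. The Brownian solution is a functional on the space of smooth measures on $\partial X$, and we need a functional on a larger space which contains $\nu$. We identify such functionals with the cokernel of an operator whose von Neumann index is zero. A cokernel need not survive when the space is enlarged, but a kernel does, and the index converts one into the other. The outcome is the next theorem, which does not involve the walk. Its terms are defined in Section~\ref{sec:modules}.

\begin{maintheorem}[Square integrable functionals on quasi-compact modules]\label{thm:functional}
Assume that $X$ is not a real hyperbolic space and that $\Gamma$ is cocompact. There is a finite dimensional representation $(\tau,V)$ of $\sG$, with
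\begin{equation}\label{eq:growth}
\|\tau(g)\|\le e^{(Q/2+1)\dist(o,go)}\qquad(g\in\sG),
\end{equation}
such that every quasi-compact module of measures which contains the Lebesgue measure carries a nonzero square integrable functional with values in $V$.
\end{maintheorem}

The notion of quasi-compactness is modelled on the theory of transfer operators in hyperbolic dynamics, as in~\cite{GL06}. The exponent $Q/2+1$ leaves no room: it is the exponent supplied by the discrete series, and it is the largest one for which our estimates work.

We return to the hitting measure, and endow $\partial X$ with its visual metric, which has Hausdorff dimension $Q$.

\begin{corollary}[Dimension drop, and general discrete groups]
In the setting of Theorem~\ref{thm:singular} one has $\dim(\nu)<Q$. Moreover, Theorem~\ref{thm:singular} holds for every Zariski dense discrete subgroup of $\sG$.
\end{corollary}

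\begin{proof}
The first claim follows from Theorem~\ref{thm:speed} and the formula $\dim(\nu)=h/\ell$ of~\cite{Tan19}. Subgroups of infinite covolume are treated by Kim and Zimmer~\cite{KZ}.
\end{proof}

\section{Preliminaries}

By~\cite{GT20} we may assume from now on that $\Gamma$ is cocompact. We choose $o$ with trivial stabilizer in $\Gamma$, identify $z\in\Gamma$ with $zo$, write $|z|=\dist(o,z)$, and fix a bounded fundamental domain $\cF\subset X$. The letter $C$ denotes constants which may change from line to line.

\subsection{Rank one geometry}

General references are~\cite{Hel84} and~\cite{Kna86}. Let $\sK$ be the stabilizer of $o$ in $\sG$. Let $a_t=\exp(tH)$ translate at unit speed along a geodesic through $o$, let $\zeta_0$ be the forward endpoint of this geodesic, and let $\sM\sA\sN$ be the stabilizer of $\zeta_0$.

For $\zeta\in\partial X$ put $b_\zeta(x,y)=\lim_{w\to\zeta}(\dist(x,w)-\dist(y,w))$. We write $(\cdot|\cdot)_x$ for the Gromov product, so that $2(z|\zeta)_x=\dist(x,z)+b_\zeta(x,z)$. We fix a hyperbolicity constant $\delta$ valid on $\overline X=X\cup\partial X$. Since $X$ is CAT$(-1)$,
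\begin{equation}\label{eq:angle}
\angle_x(y,z)\le Ce^{-(y|z)_x}\qquad(y,z\in\overline X).
\end{equation}
Whenever two points $x,y\in X$ are under discussion, we use the notation
\[
t=\dist(x,y),\qquad j=j(\zeta)=(x|\zeta)_y,\qquad\text{so that}\qquad b_\zeta(x,y)=t-2j.
\]
Thus $0\le j\le t$, and $j$ is bounded on the shadow of $y$ seen from $x$. The point at distance $t$ from $x$ on the ray to $\zeta$ is within $2j+C$ of $y$. Hence
\begin{equation}\label{eq:gromov}
(z|\zeta)_y\le\big((z|\zeta)_x-t\big)_++2j+C\qquad(z\in X).
\end{equation}

Each $x\in X$ identifies $\partial X$ with the unit sphere of $T_xX$. This gives a round metric with connection $\nabla_x$, a Lebesgue probability measure $m_x$, and spaces $C^r_x$ and $H^r_x$ of differentiable and Sobolev functions. One has $\dd m_y/\dd m_x(\zeta)=e^{Qb_\zeta(x,y)}$. We put $m=m_o$.

\begin{lemma}\label{lem:derivatives}
For each $i\ge1$ there is $C$ such that, for all $x,y\in X$ and all smooth $\psi$ on $\partial X$, one has pointwise
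\[
|\nabla_y^ij|\le Ce^{Cj},\qquad|\nabla^i_y\psi|\le Ce^{Cj}\sum_{l=1}^ie^{-lt}|\nabla_x^l\psi|.
\]
\end{lemma}

\begin{proof}
Moving the basepoint by a distance $R$ is a composition of at most $R+1$ moves of length at most one. By the chain rule and the cocycle identity, the derivatives of order at most $i$ of the resulting change of coordinates, and of the corresponding function $b$, are bounded by $Ce^{CR}$. Given $\zeta$, we may therefore replace $y$ by the point of $[x,y]$ at distance $j(\zeta)$ from $y$. So we can assume that $j(\zeta)$ is bounded, and also that $t$ is large.

Normalize so that $y=o$ and $x=a_{-t}o$. Then $\zeta=\bar n\zeta_0$, where $\bar n$ lies in a fixed compact subset of the unipotent group opposite to $\sN$. Seen from $x$, the coordinate of $\zeta$ is $a_t\bar na_{-t}$. In exponential coordinates this is a linear map of norm $e^{-t}$, which gives the second estimate. For the first, the function $B(\bar n)=b_{\bar n\zeta_0}(o,\bar no)$ is smooth, and $2j=B(\bar n)-B(a_t\bar na_{-t})$.
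\end{proof}

The \emph{essential norm} of an operator between Hilbert spaces is its distance to the compact operators.

\begin{lemma}\label{lem:zoom}
For each integer $r\ge2Q+2$ there are $s_1$ and $C$ such that, for all $x,y\in X$, the operator $Z:H^r_x\to H^r_y$ given by $Z\psi=e^{-s_1j}\psi$ has norm at most $C$ and essential norm at most $Ce^{-(Q+2)t}$.
\end{lemma}

\begin{proof}
For large $s_1$, Lemma~\ref{lem:derivatives} gives $\|Z\psi\|_{H^r_y}\le C\sum_{l=0}^re^{-lt}\|\nabla_x^l\psi\|_{L^2(m_y)}$. For $l<Q/2$ the function $|\nabla^l_x\psi|$ is bounded by $C\|\psi\|_{H^r_x}$, by the Sobolev embedding and $\dim\partial X\le Q$. For $l\ge Q/2$ we use $m_y\le e^{Qt}m_x$. This bounds the norm. It also shows that
\[
\|Z\psi\|_{H^r_y}\le Ce^{-(r-Q/2)t}\|\psi\|_{H^r_x}+Ce^{Qt/2}\|\psi\|_{H^{r-1}_x},
\]
and the embedding of $H^r_x$ in $H^{r-1}_x$ is compact.
\end{proof}

We write $\avg$ for the mean over a sphere $S(x,t)$. Its area is comparable to $e^{Qt}$ when $t\ge1$. The function $y\mapsto e^{sb_\zeta(x,y)}$ is an eigenfunction of the Laplacian $\Delta$ with eigenvalue $s(s-Q)$. The spherical function
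\begin{equation}\label{eq:spherical}
\varphi_s(t)=\avg_{y\in S(x,t)}e^{sb_\zeta(x,y)}=e^{st}\avg_{y\in S(x,t)}e^{-2sj}
\end{equation}
does not depend on $x$ or $\zeta$. Its classical expansion at infinity gives
\begin{equation}\label{eq:asymptotics}
\varphi_{Q/2}(t)\le C(1+t)e^{-Qt/2},\qquad\varphi_s(t)\asymp e^{(s-Q)t},\qquad\frac{\varphi_s'(t)}{\varphi_s(t)}=s-Q+O(e^{-2t})\qquad(s>Q+2).
\end{equation}

\subsection{Random walks on cocompact lattices}

Let $P(z,z')=\mu(z^{-1}z')$, let $A=I-P$, and let $G=\sum_{n\ge0}P^n$ be the Green function. Since $\Gamma$ is nonamenable, $G$ is bounded on $\ell^2(\Gamma)$ and inverts $A$. These matrices will act on row vectors: $(wA)(z')=\sum_zw(z)A(z,z')$. Let $D$ be the maximum of $|g|$ on the support of $\mu$.

By Ancona's theorem~\cite{Anc88}, the Martin kernels
\[
K(z,\zeta)=\lim_{y\to\zeta}\frac{G(z,y)}{G(e,y)},\qquad\check K(\xi,y)=\lim_{z\to\xi}\frac{G(z,y)}{G(z,e)}
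\]
exist for all $\xi,\zeta\in\partial X$. They satisfy $AK(\cdot,\zeta)=0$ and $\check K(\xi,\cdot)A=0$. Moreover $z\nu=K(z,\cdot)\nu$ and $y\check\nu=\check K(\cdot,y)\check\nu$, where $\check\nu$ is the hitting measure of $\check\mu(g)=\mu(g^{-1})$.

The next result is due to Blach\`ere, Ha\"issinsky and Mathieu~\cite{BHM11} for symmetric measures. See~\cite{GMM18,GT20} for the general case.

\begin{theorem}\label{thm:dichotomy}
Either $\nu$ is singular and $h<Q\ell$, or else
\begin{equation}\label{eq:rigid}
G(z,z')\asymp e^{-Q\dist(z,z')},\qquad C^{-1}m\le\nu\le Cm,\qquad C^{-1}m\le\check\nu\le Cm.
\end{equation}
\end{theorem}

The estimate on $G$ is unchanged when $\mu$ is replaced by $\check\mu$, which is why $\check\nu$ appears as well.

\subsection{Twisted operators and quasi-compact modules}\label{sec:modules}

Let $R_g$ denote right translation on $\ell^2(\Gamma)$. The group $\Gamma$ is residually finite, hence sofic. For sofic groups, Boschheidgen and Jaikin-Zapirain proved that twisting a matrix over $\C[\Gamma]$ by a finite dimensional representation multiplies its von Neumann rank by the dimension. We need the following case.

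\begin{theorem}[\cite{BJZ22}]\label{thm:twisting}
Let $\sum c_gg\in\C[\Gamma]$, and let $\tau:\Gamma\to\mathrm{GL}(V)$ be a finite dimensional complex representation. If $\sum c_gR_g$ is injective on $\ell^2(\Gamma)$, then $\sum c_gR_g\otimes\tau(g)$ is injective on $\ell^2(\Gamma)\otimes V$.
\end{theorem}

Applying this to $1-\mu$ and to the function $z\mapsto\tau(z)^{-1}F(z)$, we see that \eqref{eq:twisted} has no nonzero solution.

We now describe the setting of Theorem~\ref{thm:functional}.

\begin{definition}\label{def:module}
A \emph{quasi-compact module} is a separable Hilbert space $\cM$, continuously included in the complex measures on $\partial X$, with equivalent Hilbert norms $\|\cdot\|_x$ for $x\in X$, such that the following holds for some $r$, $s_0$ and $C$.
\begin{enumerate}
\item Each $\gamma\in\Gamma$ maps $(\cM,\|\cdot\|_x)$ isometrically onto $(\cM,\|\cdot\|_{\gamma x})$.
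\item Let $x,y\in X$, and let $\chi$ be a smooth function on $\partial X$ with
\begin{equation}\label{eq:cutoff}
|\nabla^i_y\chi(\zeta)|\le e^{-s_0(x|\zeta)_y}\qquad(0\le i\le r,\ \zeta\in\partial X).
\end{equation}
Then multiplication by $\chi$ maps $(\cM,\|\cdot\|_x)$ to $(\cM,\|\cdot\|_y)$ with norm at most $Ce^{-Qt}$ and essential norm at most $Ce^{-(Q+2)t}$.
\end{enumerate}
\end{definition}

Taking $x=y$ shows that $\|\chi\omega\|_x\le C\|\chi\|_{C^r_x}\|\omega\|_x$. Taking $\chi$ constant shows that the norms at points a bounded distance apart are uniformly equivalent.

The basic example is the space $\cS^r$ of measures with Sobolev densities, normed by $\|\psi m_x\|_x=\|\psi\|_{H^r_x}$. It is quasi-compact for $r\ge2Q+2$. This follows from Lemmas~\ref{lem:derivatives} and~\ref{lem:zoom}, because
\[
\chi\psi\,m_x=e^{-Qt}\big(\chi e^{(2Q+s_1)j}\big)(Z\psi)\,m_y.
\]

Let $(\tau,V)$ satisfy~\eqref{eq:growth} for a $\sK$-invariant Hermitian norm, and put $|v|_{go}=|\tau(g)^{-1}v|$. For a bounded linear map $\lambda:\cM\to V$, let $\|\lambda\|_x$ be its norm from $\|\cdot\|_x$ to $|\cdot|_x$. We call $\lambda$ a \emph{square integrable functional} if
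\[
\int_X\|\lambda\|_x^2\dd x<\infty,\qquad\text{or equivalently}\qquad\sum_{z\in\Gamma}\|\lambda\|_z^2<\infty.
\]

The exponent in~\eqref{eq:growth} is used through the following estimate.

\begin{lemma}\label{lem:sphere}
Fix $s>Q+2$. Let $t\ge1$, and for $y\in S(x,t)$ let $\lambda_y:\cM\to V$ and $\omega_y\in\cM$ depend measurably on $y$, with $\|\omega_y\|_y\le e^{-(Q+1)t}$. Then
\[
\frac{e^{st}}{\varphi_s(t)}\avg_{y\in S(x,t)}|\lambda_y(\omega_y)|_x\le C\Big(\int_{S(x,t)}\|\lambda_y\|_y^2\dd y\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
The left side is at most $Ce^{Qt}e^{(Q/2+1)t}e^{-(Q+1)t}\avg\|\lambda_y\|_y=Ce^{Qt/2}\avg\|\lambda_y\|_y$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Proofs of Theorems~\ref{thm:singular} and~\ref{thm:speed}}

In this section we deduce both theorems from Theorem~\ref{thm:functional}. By Theorem~\ref{thm:dichotomy} it suffices to assume~\eqref{eq:rigid} and reach a contradiction. Under this assumption $K(z,\zeta)\asymp e^{Qb_\zeta(o,z)}$ and $\check K(\xi,z)\asymp e^{Qb_\xi(o,z)}$.

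\subsection{The Na\"im kernel}

We first show that certain combinations of the measures $z\nu$ are smooth on open sets, whatever the regularity of $\nu$. The invariant measure used in the proof is the one studied by Kaimanovich~\cite{Kai94}.

\begin{lemma}\label{lem:naim}
For almost every $\xi\in\partial X$ the following holds. Let $U\subset\overline X$ be open, with $\xi\notin\overline U$. There is a function $a$ on $\Gamma$, supported within distance $D$ of the frontier of $U$ and satisfying $a(z)=O(e^{-Q|z|})$, such that
\[
\sum_{z\in\Gamma}a(z)\,z\nu=e^{2Q(\xi|\cdot)_o}\,m\qquad\text{on }U\cap\partial X.
\]
\end{lemma}

\begin{proof}
For the moment let $\xi$ be arbitrary. Put $w=\one_U\check K(\xi,\cdot)$ and $a=wA$. Both functions are $O(e^{-Q|z|})$, so they lie in $\ell^2(\Gamma)$ and $w=aG$. The support of $a$ is as stated because $\check K(\xi,\cdot)A=0$.

Let $\zeta\in U\cap\partial X$. For $z$ in the support of $a$ and $y$ near $\zeta$, the product $(z|y)_o$ is bounded, so $G(z,y)/G(e,y)\le Ce^{-Q|z|}$. Dominated convergence gives
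\[
\Theta(\xi,\zeta):=\lim_{y\to\zeta}\frac{\check K(\xi,y)}{G(e,y)}=\sum_za(z)K(z,\zeta).
\]
In particular the Na\"im kernel $\Theta$ is defined off the diagonal, and it is positive by~\eqref{eq:rigid}. It is an iterated limit of $G(z,y)/(G(z,e)G(e,y))$, so
\[
\Theta(\gamma^{-1}\xi,\gamma^{-1}\zeta)\,\check K(\xi,\gamma)K(\gamma,\zeta)=\Theta(\xi,\zeta).
\]
This says that the measure $\Theta\,\check\nu\otimes\nu$ is $\Gamma$-invariant. It is equivalent to the invariant measure $e^{2Q(\xi|\zeta)_o}m\otimes m$, which is ergodic because the geodesic flow is. So the two measures are proportional. For almost every $\xi$, the measure $\Theta(\xi,\cdot)\nu$ is therefore a positive multiple of $e^{2Q(\xi|\cdot)_o}m$, and it remains to rescale $a$.
\end{proof}

\subsection{The module generated by the hitting measure}

Put $r=2Q+2$, and let $p\ge Q+2$ be a large constant, to be fixed below. Given $x\in X$ and $\zeta\in\partial X$, write
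\[
u(z)=(z|\zeta)_x,\qquad v(z)=\dist(x,z)-u(z)\qquad(z\in\Gamma).
\]
Up to bounded errors, $v(z)$ is the distance from $z$ to the ray $[x,\zeta)$, and $u(z)$ is the position of the nearest point of the ray. Hence, uniformly in $x$, $\zeta$ and $k\ge0$,
\begin{equation}\label{eq:count}
\sum_{k\le u(z)\le k+1}e^{-2Qv(z)}\le C,\qquad\frac{\dd(z\nu)}{\dd m_x}(\zeta)\le Ce^{Q(u(z)-v(z))}.
\end{equation}

Let $\cM_x$ be the space of measures of the form
\begin{equation}\label{eq:representation}
\omega=\sum_{z\in\Gamma}e^{-p(z|\cdot)_x}\,\psi_z\cdot z\nu,\qquad\psi=(\psi_z)\in H^r_x\otimes\ell^2(\Gamma).
\end{equation}
By~\eqref{eq:count} the series converges absolutely, and $|\dd\omega/\dd m_x(\zeta)|\le C\|\psi(\zeta)\|_{\ell^2}$. We give $\cM_x$ the quotient Hilbert norm $\|\omega\|_x=\inf\|\psi\|$.

\begin{proposition}\label{prop:module}
For large $p$, the spaces $\cM_x$ coincide and form a quasi-compact module $\cM$. This module contains $m$, and the measures $\psi\cdot z\nu$, with $\psi$ smooth and $z\in\Gamma$, span a dense subspace of it.
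\end{proposition}

\begin{proof}
Equivariance and the last assertion are clear. Let $x,y\in X$, and let $\chi$ satisfy~\eqref{eq:cutoff}. We will show that multiplication by $\chi$ maps $\cM_x$ to $\cM_y$ with the required bounds. Taking $\chi$ constant then shows that $\cM_x=\cM_y$. The idea is to sweep the coefficients which lie behind $y$ onto a barrier through $y$.

Fix a smooth function $\vartheta:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For each $\zeta$ put
\[
\theta(z)=\vartheta(u(z)-t),\qquad E(z,z')=(\theta(z')-\theta(z))P(z,z').
\]
As $u$ is $1$-Lipschitz, $E$ is supported on $B\times B$, where $B=\{z:|u(z)-t|\le D+1\}$. Define a matrix $T$, also depending on $\zeta$, by
\[
T(z,z')=e^{-pu(z)}\big[\theta(z)\one_{z=z'}+(GE)(z,z')\big]e^{p(z'|\zeta)_y}.
\]

\medskip
\emph{Claim 1: If $\psi$ represents $\omega$ at $x$ as in~\eqref{eq:representation}, then $\zeta\mapsto\psi(\zeta)T(\zeta)$ represents $\omega$ at $y$.}

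The regularity of this function will follow from Claim 2; here we check the pointwise identity. Fix $\zeta$, and put $a(z)=e^{-pu(z)}\psi_z(\zeta)$ and $w=aG\in\ell^2(\Gamma)$. Let
\[
a'=(\theta w)A=\theta a+aGE.
\]
We must show that $\sum a(z)K(z,\zeta)=\sum a'(z)K(z,\zeta)$. We have $a-a'=((1-\theta)w)A$. The function $(1-\theta)w$ is supported on $\{u\le t+1\}$, and $K(\cdot,\zeta)$ is square summable on $\{u\le t+D+1\}$ by~\eqref{eq:count}. So we may exchange the order of summation, and the identity follows from $AK(\cdot,\zeta)=0$.

\medskip
\emph{Claim 2: One has $T=T_0+T_1$, where $T_0$ and $T_1$ are $C^r$ functions of $\zeta$ with values in the bounded and in the Hilbert--Schmidt operators respectively, and for $i\le r$}
\[
\|\nabla_y^iT_0\|\le Ce^{Cj}e^{-pt},\qquad\|\nabla^i_yT_1\|_{\mathrm{HS}}\le Ce^{Cj}e^{-Qt}.
\]

Write $f=O^*(g)$ if $|\nabla^i_yf|\le Ce^{Cj}g$ pointwise for all $i\le r+2$. As functions of $\zeta$, the quantities $u(z)$ and $(z|\zeta)_y-j$ differ by a constant. Apply Lemma~\ref{lem:derivatives} to the pairs $(x,y)$ and $(z,y)$, and use~\eqref{eq:gromov}. We obtain
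\[
\theta(z)=O^*(1),\qquad\theta(z)e^{p(z|\zeta)_y-pu(z)}=O^*(e^{-pt}),
\]
\[
(GE)(z,z')\,e^{p(z'|\zeta)_y}=O^*\big(\one_B(z')e^{-Q\dist(z,z')}\big).
\]
We also obtain $e^{-pu(z)}=O^*(e^{-pu(z)+c(u(z)-t)_+})$, where $c$ depends only on $r$ and $X$. We now fix $p\ge c$, so that
\[
e^{-pu(z)}=O^*\big(e^{-p\min(u(z),t)}\big).
\]

Let $\theta_1(z)=1-\vartheta(u(z)-t+D+\delta+3)$, which is also $O^*(1)$, and define
\[
T_1(z,z')=\theta_1(z)e^{-pu(z)}(GE)(z,z')e^{p(z'|\zeta)_y},\qquad T_0=T-T_1.
\]
The matrix $T_0$ only involves rows with $u(z)\ge t-C$. Hence $T_0(z,z')=O^*(e^{-pt}G(z,z'))$, which gives the first bound.

On the support of $T_1$ we have $u(z')>u(z)+\delta$. Hyperbolicity then gives $(z|z')_x\le u(z)+\delta$, and so
\[
\dist(z,z')\ge v(z)+v(z')+t-u(z)-C.
\]
It follows that
\[
T_1(z,z')=O^*\big(e^{-Qt}\cdot e^{-(p-Q)u(z)-Qv(z)}\cdot\one_B(z')e^{-Qv(z')}\big).
\]
The second bound now follows from~\eqref{eq:count}. Since we have bounded the entrywise derivatives up to order $r+2$, both functions are $C^r$ in the stated norms.

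\medskip
\emph{Claim 3: Condition 2 of Definition~\ref{def:module} holds for large $s_0$.}

By Claim 1, multiplication by $\chi$ lifts to the operator
\[
\psi\longmapsto(Z\psi)\widetilde T_0+(Z\psi)\widetilde T_1,\qquad\widetilde T_k=\chi e^{s_1j}T_k,
\]
from $H^r_x\otimes\ell^2$ to $H^r_y\otimes\ell^2$. Here $Z$ is the operator of Lemma~\ref{lem:zoom}, acting on each coordinate. For large $s_0$, the $C^r_y$ norms of $\widetilde T_0$ and $\widetilde T_1$ are at most $Ce^{-pt}$ and $Ce^{-Qt}$. This gives the bound on the norm.

Let $\Pi_N$ be finite rank coordinate projections of $\ell^2(\Gamma)$ which increase to the identity. The derivatives of $\widetilde T_1$ range over a compact set of Hilbert--Schmidt operators, so $\Pi_N\widetilde T_1\to\widetilde T_1$ in $C^r_y$. The operator $\psi\mapsto(Z\psi)\Pi_N$ has essential norm at most $Ce^{-(Q+2)t}$, with $C$ independent of $N$. Since $p\ge Q+2$, the lift has essential norm at most $Ce^{-(Q+2)t}$. Both bounds pass to Hilbert quotients.

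\medskip
\emph{Claim 4: $m\in\cM$.}

Apply Lemma~\ref{lem:naim} to two distinct points $\xi_1,\xi_2$ and to open sets $U_1,U_2$ which cover $\partial X$, obtaining functions $a_1,a_2\in\ell^2(\Gamma)$. Let $\chi_1,\chi_2$ be a smooth partition of unity on $\partial X$ subordinate to this cover. Then $m$ has the form~\eqref{eq:representation} at $o$, with
\[
\psi_z=\sum_{k=1,2}a_k(z)\,\chi_k\,e^{-2Q(\xi_k|\cdot)_o}\,e^{p(z|\cdot)_o}.
\]
The product $(z|\zeta)_o$ is bounded when $a_k(z)\ne0$ and $\zeta$ is in the support of $\chi_k$. So Lemma~\ref{lem:derivatives} gives $\|\psi_z\|_{H^r_o}\le C(|a_1(z)|+|a_2(z)|)$, which is square summable.
\end{proof}

\subsection{Quaternionic, octonionic and complex lattices}

Assume that $X$ is not a real hyperbolic space, so that $Q>1$. Let $V$ be given by Theorem~\ref{thm:functional} and $\cM$ by Proposition~\ref{prop:module}.

\begin{lemma}\label{lem:determined}
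A square integrable functional $\lambda:\cM\to V$ which vanishes on all the measures $z\nu$ is zero.
\end{lemma}

\begin{proof}
The hypothesis is invariant under translation by $\Gamma$, so it suffices to show that $\lambda(\psi\nu)=0$ for smooth $\psi$. For $z\ne o$, let $z^+$ be the endpoint of the ray from $o$ through $z$.

Let $t\ge1$, and let $q_t$ be the law of the walk at the first time that $|Z_n|\ge t$. It is supported on the finite set $\Sigma_t=\{z:t\le|z|\le t+D\}$, and $q_t(z)\le G(e,z)\le Ce^{-Qt}$. By the strong Markov property $\nu=\sum q_t(z)\,z\nu$. Hence $\lambda(\psi\nu)=\lambda(\omega)$, where
\[
\omega=\sum_{z\in\Sigma_t}q_t(z)\,(\psi-\psi(z^+))\cdot z\nu.
\]

Let $y\in S(o,t)$, let $j=(o|\zeta)_y$, and let $z\in\Sigma_t$. By~\eqref{eq:angle} we have $|\psi-\psi(y^+)|\le Ce^{j-t}$ and $|\psi(y^+)-\psi(z^+)|\le Ce^{-t+\dist(z,y)/2}$. With Lemma~\ref{lem:derivatives} this gives, for $i\le r$,
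\[
\big|\nabla_y^i\big(e^{-2sj}(\psi-\psi(z^+))\big)\big|\le Ce^{-t+\dist(z,y)/2}e^{-(2s-c')j},
\]
where $c'$ does not depend on $s$. By~\eqref{eq:gromov} we also have $(z|\zeta)_y\le2j+C$. We fix $s$ so large that the last factor is at most $Ce^{-s_0(z|\zeta)_y}$. Apply Definition~\ref{def:module} to the pair $(z,y)$. As $\|z\nu\|_z=\|\nu\|_o$, we get
\[
\|e^{-2sj}\omega\|_y\le Ce^{-(Q+1)t}\sum_{z\in\Sigma_t}e^{-(Q-1/2)\dist(z,y)}.
\]
The points of $\Sigma_t$ within distance $R$ of $y$ lie in a ball of radius $R/2+C$ centered on $[o,y]$, so there are at most $Ce^{QR/2}$ of them. Since $Q>1$, the last sum is bounded.

By~\eqref{eq:spherical}, $\omega=e^{st}\varphi_s(t)^{-1}\avg_y(e^{-2sj}\omega)$. Lemma~\ref{lem:sphere} now yields
\[
|\lambda(\psi\nu)|^2\le C\int_{S(o,t)}\|\lambda\|_y^2\dd y.
\]
The right side is integrable over $t\in[1,\infty)$, and the left side does not depend on $t$.
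\end{proof}

By Theorem~\ref{thm:functional} there is a nonzero square integrable functional $\lambda:\cM\to V$. Put $F(z)=\lambda(z\nu)$. By Lemma~\ref{lem:determined}, $F$ is not identically zero. It is harmonic because $\nu=\sum\mu(g)\,g\nu$. Moreover
\[
|\tau(z)^{-1}F(z)|\le\|\nu\|_o\,\|\lambda\|_z,
\]
which is square summable. So $F$ solves~\eqref{eq:twisted}, contradicting Theorem~\ref{thm:twisting}.

\subsection{Real hyperbolic lattices}

Now let $X$ be the real hyperbolic space of dimension $Q+1$. We average over hyperplanes, in the manner of the mass transport principle~\cite{BS01}.

Let $Y$ be a cooriented hyperplane. Orthogonal projection identifies with $Y$ each of the two open hemispheres $\partial^\pm$ that it bounds. Let $\Gamma_Y=\{z\in\Gamma:\dist(z,Y)\le D\}$. For $z\in\Gamma_Y$, let $k_{Y,z}$ be the density of $z\nu|_{\partial^+}$ with respect to the volume of $Y$. For $x\in Y$, the density of $m_x|_{\partial^+}$ is a constant multiple of $(\cosh\dist(x,\cdot))^{-Q}$. Therefore $k_{Y,z}\le Ce^{-Q\dist(z,\cdot)}$. Since $Y$ has growth rate $Q-1$, Schur's test shows that
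\[
S_Y=\sum_{z\in\Gamma_Y}\langle\,\cdot\,,k_{Y,z}\rangle\,k_{Y,z}
\]
is a bounded nonnegative operator on $L^2(Y)$.

\begin{lemma}
The operator $S_Y$ is injective.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:naim} with $\xi\in\partial^-$ and with $U$ the positive open half-space of $\overline X$. The function $a$ is supported on $\Gamma_Y$, so it is summable. If $\xi$ projects to $x\in Y$, the density of $e^{2Q(\xi|\cdot)_o}m|_{\partial^+}$ is a positive multiple of $(1+\cosh\dist(x,\cdot))^{-Q}$. Hence, for almost every $x$, this function lies in the closed span of the $k_{Y,z}$.

So an element of the kernel of $S_Y$ is annihilated by convolution with $(1+\cosh\dist)^{-Q}$. The spherical transform of this kernel is real analytic and not identically zero. By Plancherel's theorem the convolution is injective on $L^2(Y)$.
\end{proof}

For $\epsilon>0$ put $f_{Y,z}=(S_Y+\epsilon)^{-1/2}k_{Y,z}$ if $z\in\Gamma_Y$, and $f_{Y,z}=0$ otherwise. Then
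\[
\sum_z\langle\,\cdot\,,f_{Y,z}\rangle\,f_{Y,z}=S_Y(S_Y+\epsilon)^{-1}\le I,
\]
so $\|f_{Y,z}\|_2\le1$. Let $\dd Y$ be the $\sG$-invariant measure on cooriented hyperplanes. The construction is $\Gamma$-equivariant, and unfolding gives
\[
\int\tr\big(\one_\cF\,S_Y(S_Y+\epsilon)^{-1}\one_\cF\big)\dd Y=\int\sum_z\int_{Y\cap\cF}|f_{Y,z}|^2\dd Y=\int\|f_{Y,e}\|_2^2\dd Y.
\]
The right side is at most the measure of the set of hyperplanes within distance $D$ of $o$, which is finite. As $\epsilon\downarrow0$, the operators $S_Y(S_Y+\epsilon)^{-1}$ increase to the identity. So the trace on the left increases to infinity whenever $Y\cap\cF$ has positive volume. Monotone convergence gives a contradiction. This completes the proofs of Theorems~\ref{thm:singular} and~\ref{thm:speed}.

\section{Proof of Theorem~\ref{thm:functional}}

In this section $X$ is not a real hyperbolic space. We first treat the modules $\cS^r$, and then pass to a general module.

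\subsection{Discrete series}

The group $\sG$ acts on $C^\infty(\partial X,V)$ by $(g\cdot\phi)(\zeta)=\tau(g)\phi(g^{-1}\zeta)$.

\begin{proposition}\label{prop:discrete}
There are a representation $(\tau,V)$ satisfying~\eqref{eq:growth}, a discrete series representation $\pi$ of $\sG$, and a continuous equivariant injection $\iota$ of the smooth vectors of $\pi$ into $C^\infty(\partial X,V)$.
\end{proposition}

The embeddings of discrete series into principal series used in the proof are classical; see also~\cite{KW76,Bal80}.

\begin{proof}
Extend $\R H$ to a Cartan subalgebra by a Cartan subalgebra of the connected compact group $\sM$, and order the roots compatibly with $\sN$. Write weights as $(a;\eta)$, where $a$ is the value on $H$. The half sum of the positive roots is $\rho=(Q/2;\rho_\sM)$. There is exactly one positive real root $\beta$, and its coroot is $H$.

The group $\sG$ has a compact Cartan subgroup, so it has a discrete series representation $\pi$ with infinitesimal character $\rho$. Expand the $\sK$-finite matrix coefficients of $\pi(a_{-t})$ as $t\to+\infty$, and let $e^{-(Q/2+a)t}$ be an exponential of slowest decay which occurs. Square integrability gives $\operatorname{Re}a>0$. By~\cite{CM82}, this leading term yields an embedding of the $\sK$-finite vectors of $\pi$ into
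\[
I(\sigma,a)=\big\{f\in C^\infty(\sG,V_\sigma):f(gm'a_tn')=e^{-(Q/2+a)t}\sigma(m')^{-1}f(g)\text{ for }m'\in\sM,\ n'\in\sN\big\},
\]
for some irreducible representation $(\sigma,V_\sigma)$ of $\sM$. By the Casselman--Wallach theorem~\cite[Chapter 11]{Wal92}, the embedding extends continuously to smooth vectors. Let $\eta$ be the highest weight of $\sigma$. Comparing infinitesimal characters, we see that
\[
\Lambda=(a;\eta+\rho_\sM)
\]
lies in the Weyl group orbit of $\rho$. In particular $a=\langle\Lambda,\beta^\vee\rangle$ is a positive integer.

We claim that $a=1$. We use the following theorem of Trombi and Varadarajan~\cite[Section 8]{TV72}. If the $\sK$-finite matrix coefficients of the discrete series with Harish-Chandra parameter $\Lambda_0$ are $O(\varphi_{Q/2}^{1+c})$, then
\[
|\langle\Lambda_0,\alpha^\vee\rangle|\ge\frac c2\sum_{\alpha'>0}|\langle\alpha',\alpha^\vee\rangle|\qquad\text{for every noncompact root }\alpha.
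\]
In our case this applies to every $c<2a/Q$. In the order for which $\Lambda_0$ is dominant, some simple root $\alpha$ is noncompact, and for this root the left side is $1$. A Cayley transform takes $\alpha$ to $\beta$, so the right side is $c\rho(H)=cQ/2$. Hence $a\le1$, which proves the claim.

Consider the weight $\varpi=(Q/2+1;\eta)=\Lambda-s_\beta\rho$. It lies in the root lattice. We check that it is dominant by listing the elements $\Lambda$ of the orbit of $\rho$ which are dominant for $\sM$ and have $a=1$. Exponents denote repeated entries.
\begin{itemize}
\item \emph{Quaternionic case, type $C_{n+1}$.} Here $\rho=(n+1,n,\dotsc,1)$ and $\beta=e_1+e_2$. The first two entries of $\Lambda$ are $(k+1,-k)$ with $1\le k\le n$, and the others are the remaining entries of $\rho$ in decreasing order. Thus
\[
\varpi=(n+1+k,\ n+1-k,\ 2^{\,n-k},\ 0^{\,k-1}).
\]
\item \emph{Octonionic case, type $F_4$.} Here $\rho=\frac12(11,5,3,1)$ and $\beta=e_1$. The only candidates with the same length as $\rho$ are $\Lambda=\frac12(1,11,5,3)$ and $\Lambda=\frac12(1,9,7,5)$. Thus $\varpi=(6,3,1,1)$ or $\varpi=(6,2,2,2)$. Dominance means $\varpi_2\ge\varpi_3\ge\varpi_4\ge0$ and $\varpi_1\ge\varpi_2+\varpi_3+\varpi_4$.
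\item \emph{Complex case, type $A_n$.} Here $\rho=(\frac n2,\dotsc,-\frac n2)$ and $\beta=e_1-e_{n+1}$. The first and last entries of $\Lambda$ are $\frac n2-k$ and $\frac n2-k-1$, with $0\le k\le n-1$. Thus
\[
\varpi=(n-k,\ 1^{\,k},\ (-1)^{\,n-1-k},\ -k-1).
\]
\end{itemize}
In each case $\varpi$ is dominant. Let $(\tau,V)$ be the irreducible representation with highest weight $\varpi$, endowed with a Hermitian norm invariant under the compact real form. Then $H$ acts as a Hermitian operator with spectrum in $[-Q/2-1,Q/2+1]$, which gives~\eqref{eq:growth}. Its top eigenspace is fixed pointwise by $\sN$, and is isomorphic to $V_\sigma$ as a representation of $\sM$. Therefore $I(\sigma,1)$ embeds in $C^\infty(\partial X,V)$, by sending $f$ to the function $g\zeta_0\mapsto\tau(g)f(g)$.
\end{proof}

\begin{corollary}\label{cor:smooth}
For all large $r$, the module $\cS^r$ carries a nonzero square integrable functional with values in $V$.
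\end{corollary}

\begin{proof}
Let $\Omega\ge0$ be the Casimir operator of $\sK$. The Casimir operator of $\sG$ acts on $\pi$ by a scalar, so the powers of $1+\Omega$ define the topology of the smooth vectors. Hence $\|\iota w\|_{L^2}\le C\|(1+\Omega)^kw\|$ for some $k$. The map $\iota$ commutes with $\Omega$, which is elliptic on $\partial X$. So $\iota$ extends to a bounded map from $\pi$ to $H_o^{-2k}\otimes V$, and to a Hilbert--Schmidt map to $H_o^{-r}\otimes V$ for large $r$.

Choose a smooth vector $w\ne0$, and put $\lambda(\omega)=\int\iota w\dd\omega$. Then $\|\lambda\|_{go}\le\|\iota\pi(g^{-1})w\|_{H_o^{-r}\otimes V}$. By Schur's orthogonality relations, the integral over $\sG$ of the square of the right side is a finite multiple of $\|\iota\|_{\mathrm{HS}}^2\|w\|^2$.
\end{proof}

\subsection{A transfer operator of index zero}

Let $\cM$ be a quasi-compact module. Let $\cH(\cM)$ be the space of measurable maps $x\mapsto\Phi_x\in\cM\otimes V^*$ with $\int_X\|\Phi_x\|_x^2\dd x<\infty$. In this definition we may use the norms at $\gamma o$ for all $x\in\gamma\cF$. So, as a unitary representation of $\Gamma$,
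\[
\cH(\cM)\cong\ell^2(\Gamma)\otimes L^2(\cF,\cM\otimes V^*).
\]
The dual space consists of the maps $x\mapsto\lambda_x\in\Hom(\cM,V)$ with $\int_X\|\lambda_x\|^2_x\dd x<\infty$. The square integrable functionals are its constant elements.

We recall the Fredholm theory of Breuer~\cite{Bre68}. The bounded operators on $\cH(\cM)$ which commute with $\Gamma$ form a semifinite von Neumann algebra. The \emph{$\Gamma$-compact} operators are the norm limits of those whose range has finite von Neumann dimension $\dim_\Gamma$. They form an ideal, which contains $R_\gamma\otimes J$ for every compact operator $J$. If $S$ is invertible modulo this ideal, then $\ker S$ and $\ker S^*$ have finite dimension. The index $\dim_\Gamma\ker S-\dim_\Gamma\ker S^*$ is constant along norm continuous paths of such operators.

Fix a large $s$, depending on the constants in Definition~\ref{def:module}. For a radial kernel $\kappa$ on $X$ put
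\[
(L_\kappa\Phi)_y=\int_X\kappa(x,y)\,e^{sb(x,y)}\Phi_x\dd x,\qquad\widehat\kappa(s')=\int_X\kappa(o,y)\varphi_{s'}(|y|)\dd y.
\]
Here $e^{sb(x,y)}$ is a function of $\zeta$, acting on $\cM$ by multiplication. The cocycle identity for $b$ gives $L_\kappa L_{\kappa'}=L_{\kappa*\kappa'}$, and we also have $\widehat{\kappa*\kappa'}=\widehat\kappa\,\widehat{\kappa'}$.

\begin{lemma}\label{lem:essential}
For $\kappa\ge0$ with $\widehat\kappa(s+2)<\infty$, the operator $L_\kappa$ has norm at most $C\widehat\kappa(s+2)$, and its distance to the $\Gamma$-compact operators is at most $C\widehat\kappa(s-\frac12)$. The constant does not depend on $\kappa$.
\end{lemma}

\begin{proof}
We have $e^{sb(x,y)}=e^{st}e^{-2sj}$. By Lemma~\ref{lem:derivatives}, a fixed multiple of $e^{-2sj}$ satisfies~\eqref{eq:cutoff}. Consider multiplication by $e^{sb(x,y)}$ on $\cM\otimes V^*$, from the norm at $x$ to the norm at $y$. By~\eqref{eq:growth}, its norm and its essential norm are at most
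\[
Ce^{(s-Q/2+1)t}\qquad\text{and}\qquad Ce^{(s-Q/2-1)t}.
\]
By Schur's test, an operator valued kernel bounded in norm by a radial kernel $f$ defines an operator of norm at most $\widehat f(Q/2)$. By~\eqref{eq:asymptotics},
\[
e^{(s-Q/2+1)t}\varphi_{Q/2}(t)\le C\varphi_{s+2}(t),\qquad e^{(s-Q/2-1)t}\varphi_{Q/2}(t)\le C\varphi_{s-1/2}(t).
\]
The first assertion follows.

For the second, the first assertion allows us to assume that $\kappa$ is continuous and vanishes for large $t$. The kernel of $L_\kappa$ is then norm continuous and compactly supported on $\overline\cF\times X$. Approximate it uniformly on $\cF\times X$ by a kernel which is constant on finitely many small product sets and zero elsewhere. Write each of the constant values as a compact operator plus an operator whose norm is close to the essential norm, and extend by equivariance. The compact parts give a finite sum of operators $R_\gamma\otimes J$ with $J$ compact. By Schur's test the remaining part has norm at most $C\widehat\kappa(s-\frac12)$, up to an arbitrarily small error.
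\end{proof}

We now take for $\kappa$ the positive kernel of the resolvent $N(N+s(s-Q)-\Delta)^{-1}$. For $s'\ge Q$ one has
\[
\widehat\kappa(s')=\frac N{N+s(s-Q)-s'(s'-Q)}
\]
as long as the denominator is positive. We fix $N$ so large that this includes $s'=s+2$, and write $L=L_\kappa$. Note that $\widehat\kappa(s)=1$ and $\widehat\kappa(s-\frac12)<1$. The transpose of $L$ is given by
\[
(L^*\lambda)_x(\omega)=\int_X\kappa(x,y)\,\lambda_y\big(e^{sb(x,y)}\omega\big)\dd y.
\]

\begin{lemma}\label{lem:index}
The operator $L$ has a nonzero fixed vector if and only if $L^*$ has one.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:essential}, the distance from $L^k$ to the $\Gamma$-compact operators is at most $C\widehat\kappa(s-\frac12)^k$. So $L$ has spectral radius less than $1$ modulo this ideal, and $I-cL$ is invertible modulo the ideal for $0\le c\le1$. Thus $I-L$ has the same index as $I$, namely zero. A nonzero closed invariant subspace has positive von Neumann dimension, so the lemma follows.
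\end{proof}

For fixed $\zeta$, the kernel $\kappa(x,y)e^{sb_\zeta(x,y)}$ defines a Markov chain on $X$ which drifts towards $\zeta$. The next lemma is a Liouville property for this family of chains.

\begin{lemma}\label{lem:liouville}
The fixed vectors of $L^*$ are exactly the square integrable functionals on $\cM$.
\end{lemma}

\begin{proof}
For every $\zeta$ we have $\int\kappa(x,y)e^{sb_\zeta(x,y)}\dd y=\widehat\kappa(s)=1$. So constant maps are fixed.

Conversely, suppose that $L^*\lambda=\lambda$, and put $f_x(\omega)=\lambda_x(e^{sb(o,x)}\omega)$. Then $f=\kappa*f$. This convolution converges absolutely in $L^1_{\mathrm{loc}}$, by the domination in the proof of Lemma~\ref{lem:essential}. Hence $\Delta f=s(s-Q)f$ in the sense of distributions. After a modification on a null set, $f$ and $\lambda$ are therefore smooth in $x$.

Fix $x$ and a unit vector $w\in T_xX$. For $y\in\overline X\setminus\{x\}$, let $c(y)$ be the cosine of the angle at $x$ between $w$ and the direction of $y$. The eigenfunction $f$ satisfies
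\begin{equation}\label{eq:mean}
f_x=\frac1{\varphi_s(t)}\avg_{y\in S(x,t)}f_y,\qquad\partial_wf=\frac{s(s-Q)}{\varphi_s'(t)}\avg_{y\in S(x,t)}c(y)f_y.
\end{equation}
The first identity is the mean value property. Together with the divergence theorem it gives
\[
\int_{B(x,t)}f_y\dd y=\frac{\operatorname{area}(S(x,t))\,\varphi_s'(t)}{s(s-Q)}\,f_x.
\]
To get the second, differentiate this along a Killing field equal to $w$ at $x$. The normal component of the field at $y\in S(x,t)$ is $c(y)$, because a Killing field has constant inner product with the velocity of a geodesic.

The derivative of $b_\zeta(o,\cdot)$ along $w$ is $c(\zeta)$. Differentiating $\lambda_x(\omega)=f_x(e^{-sb(o,x)}\omega)$ and using~\eqref{eq:mean}, we find
\[
(\partial_w\lambda)(\omega)=\frac{s\,e^{st}}{\varphi_s(t)}\avg_{y\in S(x,t)}\lambda_y(\chi_y\omega),\qquad\chi_y(\zeta)=\Big(\frac{(s-Q)\varphi_s(t)}{\varphi'_s(t)}\,c(y)-c(\zeta)\Big)e^{-2sj}.
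\]
Let $t\ge1$. By~\eqref{eq:asymptotics} the coefficient of $c(y)$ is $1+O(e^{-2t})$, and by~\eqref{eq:angle} we have $|c(y)-c(\zeta)|\le Ce^{j-t}$. By Lemma~\ref{lem:derivatives}, the derivatives $\nabla_y^ic$ with $1\le i\le r$ are bounded by $Ce^{Cj-t}$. As $s$ is large, a fixed multiple of $e^t\chi_y$ satisfies~\eqref{eq:cutoff}. Therefore
\[
\|\chi_y\omega\|_y\le Ce^{-(Q+1)t}\|\omega\|_x.
\]
Lemma~\ref{lem:sphere} gives $\|\partial_w\lambda\|_x^2\le C\int_{S(x,t)}\|\lambda_y\|^2_y\dd y$ for all $t\ge1$. The right side is integrable in $t$, so $\partial_w\lambda=0$. Thus $\lambda$ is constant.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:functional}}

Let $V$ be given by Proposition~\ref{prop:discrete}, and let $\cM$ be a quasi-compact module containing $m$. By the Sobolev embedding and the remarks after Definition~\ref{def:module}, there is a bounded inclusion $\cS^r\subset\cM$ for all large $r$. By cocompactness its norm is bounded uniformly in the basepoint. We thus obtain an inclusion
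\[
\cH(\cS^r)\subset\cH(\cM).
\]
Choose $s$ and $N$ large enough for both modules. Then this inclusion commutes with $L$.

By Corollary~\ref{cor:smooth} and Lemma~\ref{lem:liouville}, $L^*$ has a nonzero fixed vector in the dual of $\cH(\cS^r)$. By Lemma~\ref{lem:index}, $L$ has a nonzero fixed vector in $\cH(\cS^r)$, and hence in $\cH(\cM)$. By Lemma~\ref{lem:index} again, $L^*$ has a nonzero fixed vector in the dual of $\cH(\cM)$. By Lemma~\ref{lem:liouville}, this vector is a square integrable functional on $\cM$. \qed

\section{Finite support and open questions}

For quaternionic and octonionic lattices, the decisive use of finite support is Theorem~\ref{thm:twisting}. In these two cases it has a short arithmetic explanation. The lattice is arithmetic, and since it is cocompact, $\tau|_\Gamma$ has a Galois conjugate which is unitary. Von Neumann rank over $\C[\Gamma]$ is invariant under automorphisms of $\C$ by~\cite{JZ19}, and twisting by a unitary representation only multiplies the rank by the dimension. This argument has no analogue for infinite sums, however fast they converge.

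\begin{question}
Can a cocompact lattice in $\mathrm{Sp}(n,1)$, $n\ge2$, carry an admissible measure with all exponential moments whose hitting measure is absolutely continuous?
\end{question}

Admissibility enters through Ancona's theorem and Theorem~\ref{thm:dichotomy}. Our proof does not cover a support which generates $\Gamma$ only as a group.

\begin{question}
Does Theorem~\ref{thm:singular} hold for such measures on quaternionic and octonionic lattices?
\end{question}

\end{document}
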